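\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}
\def\ise{\mathcal{I}}
\def\emp{\mathcal{E}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Branched polymers above eight dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{branched polymers, upper critical dimension, infrared bound, hard-sphere gas, integrated super-Brownian excursion}

\begin{abstract}
We prove that branched polymers of hard spheres in $\R^d$ have mean-field behavior in every dimension $d\geq 9$. We find the leading singularity of the generating function of their volumes, and we show that a large random polymer, rescaled by the fourth root of its order, converges to integrated super-Brownian excursion. The proof uses no small parameter and no lace expansion. We also show that mean-field behavior fails for $d\leq 7$. It follows that the density of the hard-sphere gas has a square-root singularity at negative activity in every dimension at least seven, and in no dimension at most five.
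\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A {\bf branched polymer} of order $n$ in $\R^d$ consists of $n$ labeled balls of diameter one which do not overlap and which touch along the edges of a tree. The directions of the edges serve as coordinates, and they give the space of polymers a volume $V_n$. Brydges and Imbrie \cite{bi} proved the dimensional reduction of Parisi and Sourlas \cite{ps} for this model: the $V_n$ are, up to explicit factors, the Mayer coefficients of the hard-sphere gas in $\R^{d-2}$. This determines $V_n$ for $d=2,3$. Kenyon and Winkler \cite{kw} found an elementary proof in these two dimensions and showed that the spatial diameter in $\R^3$ has order $n^{1/2}$. M\'esz\'aros and Postnikov \cite{mp} extended the planar formula to central hyperplane arrangements, and Helmuth \cite{he} did the same for dimensional reduction.

For $d\geq 4$ the gas has not been solved, so these identities do not tell us how $V_n$ grows or what a large polymer looks like. The prediction \cite{li, ps} is that self-avoidance becomes irrelevant exactly when $d>8$. In that range $V_n/n!$ should behave like $z_c^{-n}n^{-5/2}$, and a polymer should have size $n^{1/4}$. We prove this prediction in the following form. Let $z_c$ be the radius of convergence of $\chi(z)=\sum_n n^2V_nz^n/n!$.

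\vspace{.05in}

\noindent {\bf Theorem.} {\it Let $d\geq 9$. There is a constant $p>0$ such that, as $z\uparrow z_c$ and $n\to\infty$,
$$\chi(z)\sim\frac{1}{\sqrt{2p(1-z/z_c)}},\qquad \sum_{k\geq n}\frac{kV_kz_c^k}{k!}\sim\sqrt{\frac{2}{\pi p n}}.$$
Choose $n$ with probability proportional to the $n$th term of $\chi(z)$, and choose a uniformly random polymer of order $n$. As $z\uparrow z_c$, its mass distribution, rescaled by $n^{-1/4}$, converges in law to a dilate of integrated super-Brownian excursion. For $2\leq d\leq 7$ both displayed formulas are false.}

\vspace{.05in}

The closest earlier results concern lattice trees. Hara and Slade \cite{hs, hs2} obtained the mean-field exponents, and Derbez and Slade \cite{ds} the scaling limit, by the lace expansion. That method needs a small parameter: either $d$ is large, or the bonds are much longer than the range of the exclusion. The computer-assisted work of Fitzner and van der Hofstad \cite{fh} reaches about sixteen dimensions for nearest-neighbor trees. The recent method of Duminil-Copin, Markar, Panis and Slade \cite{dmps} avoids the expansion, but also needs a small parameter. Hard spheres in $\R^9$ have no such parameter. For spin systems, reflection positivity gives mean-field behavior in all dimensions above the critical one \cite{a, fr}. We know of no earlier result of this kind for self-avoiding trees. In one respect our conclusions are weaker than those of \cite{hs2, ds}: they average over the order $n$. We also leave $d=8$ open.

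The main step is an infrared bound. The divergence theorem and an isoperimetric inequality show that paths in a polymer spread out at least as fast as a random walk. Finner's inequality then bounds the three-point function by the power $3/2$ of the two-point function. A second moment argument bounds the two-point function by the power $2/3$ of the three-point function. Above eight dimensions the large scales contribute little to the last bound, and the two estimates close.

The paper is organized as follows. In Section \ref{sec:def} we define polymers with random contact distances and state the Theorem for them. In Section \ref{sec:cut} we cut and glue polymers, and in Section \ref{sec:ir} we prove the infrared bound. In Section \ref{sec:inf} we construct the infinite polymer, which we use in Section \ref{sec:proof} to finish the case $d\geq9$. Section \ref{sec:low} treats $d\leq 7$. In Section \ref{sec:gas} we apply the results to the hard-sphere gas.

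\section{Polymers with random contact distances}
\label{sec:def}

In this section we define the model and state our results. As in \cite{kw, mp}, each pair of vertices has its own contact distance $R_{ij}$. We take these distances to be independent and identically distributed, which gives a family of the soft polymers of \cite{bi}.

Let $d\geq 2$ and $0<\delta\leq 1$. Let $R$ be a random variable with values in $[\delta,1]$ whose support contains $1$. Hard spheres are the case $R=1$. With $\sigma_R$ the surface measure on the sphere of radius $R$, put
$$U(x)=\PP(R\leq |x|),\qquad \beta=\E[R^{-1}\sigma_R].$$
A {\bf polymer} $P$ of order $|P|=n$ is a tree $T$ on $[n]$ together with points $x_1,\ldots,x_n\in\R^d$, up to translation. The {\bf volume} on polymers of order $n$ is the sum over $T$ of the measures
$$\prod_{ij\in T}\beta\big(d(x_i-x_j)\big)\prod_{ij\notin T}U(x_i-x_j),$$
and $V_n$ is its total mass. Edges have length at most $1$, and vertices are at least $\delta$ apart. Thus the degrees are bounded, and so is the number of vertices in any unit ball.

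Let $\mu_z$ be the sum over $n$ of $z^n/n!$ times the volume, and let
$$\rho(z)=\int|P|\,d\mu_z,\qquad \chi(z)=\int|P|^2\,d\mu_z=z\rho'(z).$$
The radius of convergence $z_c$ of these series is positive by Cayley's formula. It is finite, as one sees from paths all of whose steps have first coordinate greater than $1/2$.

An {\bf arm} is a polymer with two marked vertices, possibly equal, called the {\bf root} and the {\bf tip}. We put the root at the origin and write $X$ for the position of the tip. The measure $\mu_z$ times counting measure on the marks has mass $\chi$. For $z<z_c$ let $\PP_z$ be its normalization, and let $\xi(z)^2=\E_z|X|^2$.

{\bf Integrated super-Brownian excursion} \cite{al} is a random probability measure $\ise$ on $\R^d$. It is the scaling limit of the mass distribution of an embedded tree with no self-avoidance. We recall its moments in (\ref{eq:ise}).

\begin{theorem}\label{main}
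Let $d\geq 9$. There are constants $p,\kappa>0$ with the following properties.

{\rm (a)} As $z\uparrow z_c$, we have $\chi(z)\sim(2p(1-z/z_c))^{-1/2}$ and $\xi(z)^2\sim d\kappa\chi(z)$.

{\rm (b)} As $n\to\infty$, we have $\sum_{k\geq n}kV_kz_c^k/k!\sim\sqrt{2/(\pi pn)}$.

{\rm (c)} Let $A$ have law $\PP_z$. As $z\uparrow z_c$, the uniform probability measure on the points $|A|^{-1/4}x_v$, $v\in A$, converges in law, for the weak topology, to $\ise$ dilated by $\kappa^{1/2}p^{-1/4}$.
\end{theorem}

\begin{theorem}\label{low}
Let $d\geq 2$ and $t=\max(0,1-4/d)$. Then $\sum_n n^{1+t}V_nz_c^n/n!=\infty$. In particular, parts {\rm (a)} and {\rm (b)} of Theorem \ref{main} fail for $d\leq 7$.
\end{theorem}

Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and the law of $R$, unless we say otherwise.

\section{Cutting and gluing polymers}
\label{sec:cut}

In this section we collect the identities and inequalities that hold in every dimension. We fix $z<z_c$ and drop it from the notation. Functions bounded by a power of the order are then integrable.

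For two polymers $P,Q$ placed in $\R^d$, let $w(P,Q)=\prod_{a\in P,\,b\in Q}U(x_a-x_b)$. If $F(P,Q)$ is invariant under simultaneous translations, let
$$I(F)=\iint\mu(dP)\mu(dQ)\int_{\R^d}\big(1-w(P,Q+x)\big)F(P,Q+x)\,dx.$$
For hard spheres this is the integral of $F$ over overlapping pairs. Deleting a directed edge $e$ from a polymer leaves a component $P_e$ at its tail and a component $Q_e$ at its head. Let $y_e$ be the vector of $e$.

\begin{lemma}\label{cut} {\rm (Cutting Lemma)}
Let $\Phi(P,Q)\in\R^d$ and $F(P,Q)\geq0$ be invariant under simultaneous translations. Suppose that $\Phi$ is continuously differentiable under translations of $Q$, and that $\Phi$ and its divergence in this variable are bounded by a power of $|P|+|Q|$ when $P,Q$ are within distance $1$. Put $F^*(P,Q)=\sup_{|x|\leq 1}F(P,Q+x)$. Then
$$\int\sum_e y_e\cdot\Phi(P_e,Q_e)\,d\mu=I(\dv\Phi),\qquad \int\sum_eF(P_e,Q_e)\,d\mu\leq d\delta^{-2}I(F^*).$$
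\end{lemma}

\begin{proof}
Fix $P,Q$, and take independent copies $R_{ab}$ of $R$ for $a\in P$, $b\in Q$. Let $\Omega$ be the union of the open balls with centers $x_a-x_b$ and radii $R_{ab}$. Then $\PP(x\in\Omega)=1-w(P,Q+x)$. By rotation invariance the centers are distinct for almost all $P,Q$. Hence almost every $x\in\partial\Omega$ lies on exactly one of the spheres. Write $R(x)$ for its radius and $n(x)$ for the outer normal.

If this sphere belongs to the pair $a,b$, then adding the edge from $a$ to $b$ turns $P\cup(Q+x)$ into a polymer, and the new edge has vector $R(x)n(x)$. This reverses the deletion of an edge. The labels are accounted for by $\binom nk/n!=1/(k!(n-k)!)$. So for nonnegative or integrable $f$,
$$\int\sum_ef(P_e,Q_e,y_e)\,d\mu=\iint\mu(dP)\mu(dQ)\,\E\int_{\partial\Omega}f\big(P,Q+x,R(x)n(x)\big)\frac{d\sigma(x)}{R(x)}.$$
The identity now follows from the divergence theorem on $\Omega$.

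For the inequality, join each such $x\in\partial\Omega$ to the center of its sphere. For every interior point of this segment, $x$ is the unique nearest point of $\R^d\setminus\Omega$. The open segments are therefore disjoint. They lie in $\Omega$, have length at most $1$, and sweep out the volume $R(x)\,d\sigma(x)/d$. Thus $\int_{\partial\Omega}FR\,d\sigma\leq d\int_\Omega F^*dx$, and $R^{-1}\leq\delta^{-2}R$.
\end{proof}

For vertices $a,v,u$ write $X=x_v-x_a$ and $Y=x_u-x_a$, and let $\ell$ be the number of edges between $a$ and $v$. Define the {\bf two-point} and {\bf three-point measures} $G$ and $H$, and their counterparts $J$ and $J_3$ for overlapping pairs, by
\begin{align*}
G(f)&=\int\sum_{a,v}f\,d\mu, & J(f)&=I\Big(\sum_{a\in P,\ v\in Q}f\Big),\\
H(f)&=\int\sum_{a,v,u}f\,d\mu, & J_3(f)&=I\Big(\sum_{a\in P,\ v\in Q,\ u\in P\cup Q}f\Big).
\end{align*}
We identify events with their indicators, and write $H(f;D)$ for $H(f1_D)$. Note that $G(1)=\chi$ and $H(1)=z\chi'$. Let
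$$g(L)=G(|X|\leq L).$$

The edges with $a\in P_e$ and $v\in Q_e$ form the path from $a$ to $v$. There are $\ell$ of them, and their vectors add up to $X$. Lemma \ref{cut} therefore gives, for a vector field $\Phi(X)$ and a function $\psi(X,Y)$,
\begin{align}
G(X\cdot\Phi)&=J(\dv\Phi),\label{eq:w2}\\
H(|X|^2\psi)&=J_3\big(d\,\psi+X\cdot\nabla_X\psi+1_{u\in Q}\,X\cdot\nabla_Y\psi\big),\label{eq:w3}
\end{align}
as well as
\begin{equation}\label{eq:iso}
H(\ell;\ r'\leq|X|\leq r,\ |Y|\leq L)\leq CJ_3(r'-1\leq|X|\leq r+1,\ |Y|\leq L+1).
\end{equation}
Equation (\ref{eq:w2}) is the Ward identity that Brydges and Imbrie \cite[(1.17)]{bi2} derived from supersymmetry.

We next glue arms at their roots. Let $w^\circ(A,B)$ be the product of $U(x_a-x_b)$ over the non-root vertices $a\in A$, $b\in B$. Gluing is a measure-preserving bijection between the following two kinds of objects:
\begin{itemize}
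\item $k$-tuples of arms, with the measure $z^{1-k}\chi^k\prod_{i<j}w^\circ(A_i,A_j)\,\PP_z^{\otimes k}$;
\item polymers with a chosen vertex $o$, a distribution of the branches at $o$ into $k$ numbered classes, and for each class a tip that lies in it or equals $o$, with the measure $\mu$ times counting measure.
\end{itemize}
Any three vertices of a polymer arise as tips in this way. Indeed, take $o$ to be their median, the vertex common to the three paths between them.

\begin{lemma}\label{tripod}
For $z\geq z_c/2$, $j\geq 1$ and $r\leq L$,
$$H(\ell\leq j,\ |X|\leq r,\ |Y|\leq L)\leq Cj^{3/2}\,g(r)^{1/2}\,g(2L).$$
\end{lemma}

\begin{proof}
Let $A_1,A_2,A_3$ be independent arms with tips $a,v,u$. Put $L_{12}=r$ and $L_{13}=L_{23}=2L$. For $i<k$, let $f_{ik}$ equal $w^\circ(A_i,A_k)$ if the tip of $A_i$ is at most $j$ edges from the root and the two tips are within distance $L_{ik}$. Otherwise let $f_{ik}=0$. The left hand side is at most $z^{-2}\chi^3\E[f_{12}f_{13}f_{23}]$. Since $0\leq f_{ik}\leq1$, two applications of the Cauchy--Schwarz inequality give
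$$\E[f_{12}f_{13}f_{23}]\leq(\E f_{12}\ \E f_{13}\ \E f_{23})^{1/2}.$$
Now glue only $A_i$ and $A_k$. Given the resulting polymer and its two tips, there are at most $j+1$ choices for $o$, and boundedly many ways to distribute the branches at $o$. Hence $z^{-1}\chi^2\E f_{ik}\leq Cj\,g(L_{ik})$.
\end{proof}

The inequality for $f_{12}f_{13}f_{23}$ is a case of Finner's inequality \cite{fi}. A bound with the same square roots was proved for percolation by Gladkov \cite{g}. The first half of the next lemma is the standard tree-graph bound \cite{bfg, th}.

\begin{lemma}\label{lower}
We have $\chi(z)^{-2}\leq z^{-2}-z_c^{-2}$. Moreover $\xi^2\leq C\chi$, and $g(L)\geq cL^2$ at $z=z_c$.
\end{lemma}

\begin{proof}
Let $\chi_N$ be the sum of the first $N$ terms of $\chi$. Cutting at the median and dropping the factors $w^\circ$ gives $z\chi_N'\leq z^{-2}\chi_N^3$ for all $z>0$. Integrate from $z$ to $z'>z_c$, let $N\to\infty$, and let $z'\downarrow z_c$. This proves the first claim, so $\chi$ takes every positive value.

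By (\ref{eq:w2}) with $\Phi=X$, we have $\chi\xi^2=dJ(1)\leq C_0\chi^2$. Choose $z$ with $\chi(z)=L^2/(2C_0)$. Markov's inequality gives $g(L)\geq\chi/2$ at this $z$, and $g(L)$ increases with $z$.
\end{proof}

\section{The infrared bound}
\label{sec:ir}

In this section we show that the lower bound on $g$ in Lemma \ref{lower} is sharp. Until the end of Section \ref{sec:proof} we assume that $d\geq 9$ and $z_c/2\leq z<z_c$.

\begin{theorem}\label{ir}
We have $g(L)\leq CL^2$ for all $L\geq 1$, uniformly in $z$.
\end{theorem}

Let
$$K=\sup_{L\geq1}\frac{g(L)}{L^2},\qquad \Lambda(L)=\min(KL^2,\chi).$$
Then $0<K\leq\chi<\infty$. For $t,L\geq1$ we have $g(L)\leq\Lambda(L)$ and $\Lambda(tL)\leq t^2\Lambda(L)$. We first bound the three-point measure in terms of $K$.

\begin{lemma}\label{three}
For $1\leq r\leq L$,
\begin{align}
H(|X|\leq r,\ |Y|\leq L)&\leq CK^{1/2}\,r^4\,\Lambda(L),\label{eq:ball}\\
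H(\ell;\ |X|\leq r,\ |Y|\leq L)&\leq CK^{1/2}\,r^6\,\Lambda(L),\label{eq:len}\\
H(r-1\leq|X|\leq r,\ |Y|\leq L)&\leq CK^{1/2}\,r^{17/5}\,\Lambda(L).\label{eq:shell}
\end{align}
\end{lemma}

\begin{proof}
Let $M$ be the supremum of $H(|X|\leq r,|Y|\leq L)/(r^4\Lambda(L))$ over $1\leq r\leq L$. It is finite because $z<z_c$. Fix $r,L$ and put
$$q=\frac{|X|^2}{r^2}+\frac{|Y|^2}{(20L)^2},\qquad\psi=(1+q)^{-17/4}.$$
Then $X\cdot\nabla_X\psi\geq-\frac{17}2\psi$ and $|X\cdot\nabla_Y\psi|\leq\frac{17}2\cdot\frac r{40L}\psi\leq\frac14\psi$. As $d\geq 9$, the integrand on the right hand side of (\ref{eq:w3}) is at least $\psi/4$. On the left hand side, $|X|^2\psi\leq r^2(1+q)^{-13/4}$, and $H(q\leq t^2)\leq 400\,t^6Mr^4\Lambda(L)$ for $t\geq1$. Since $13/2>6$, we can sum over $t=1,2,4,\ldots$ to get
\begin{equation}\label{eq:psi}
J_3(\psi)\leq4H(|X|^2\psi)\leq CMr^6\Lambda(L).
\end{equation}
By (\ref{eq:iso}), there is a constant $C_1\geq1$ with
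\begin{equation}\label{eq:lenM}
H(\ell;\ |X|\leq r,\ |Y|\leq L)\leq C_1Mr^6\Lambda(L).
\end{equation}
On the other hand, Lemma \ref{tripod} gives
\begin{equation}\label{eq:short}
H(\ell\leq j,\ |X|\leq r,\ |Y|\leq L)\leq CK^{1/2}j^{3/2}r\Lambda(L).
\end{equation}
Take $j=2C_1r^2$, and use (\ref{eq:lenM}) for $\ell>j$ and (\ref{eq:short}) for $\ell\leq j$. The result is
$$H(|X|\leq r,\ |Y|\leq L)\leq\big(M/2+CK^{1/2}\big)r^4\Lambda(L).$$
Taking the supremum shows that $M\leq CK^{1/2}$. This proves (\ref{eq:ball}) and (\ref{eq:len}).

For $r<4$, (\ref{eq:shell}) follows from (\ref{eq:ball}). For $r\geq4$, choose a smooth nondecreasing function $\theta$ with values in $[0,5]$ that vanishes on $[0,r-3]$ and has $\theta'=1$ on $[r-2,r+1]$. Apply (\ref{eq:w3}) to $\theta(|X|)\psi$. The integrand on the right is at least $|X|\theta'(|X|)\psi$. So (\ref{eq:psi}) and (\ref{eq:iso}) give
$$H(\ell;\ r-1\leq|X|\leq r,\ |Y|\leq L)\leq CK^{1/2}r^5\Lambda(L).$$
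Together with (\ref{eq:short}), this bounds the left hand side of (\ref{eq:shell}) by $CK^{1/2}(r^5/j+j^{3/2}r)\Lambda(L)$. Take $j=r^{8/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ir}]
Fix $L\geq1$. For $\psi=(1+|X|^2/L^2)^{-3}$ we have $\dv(X\psi)\geq(d-6)\psi$. Hence (\ref{eq:w2}) and a dyadic sum give
\begin{equation}\label{eq:J}
J(|X|\leq3L)\leq C\,G(|X|^2\psi)\leq CKL^4.
\end{equation}

We bound the same quantity from below. Consider polymers $P,Q$ with marked vertices $u\in P$, $v\in Q$ and a relative translation. Give them the product of $\mu\otimes\mu$, counting measure and Lebesgue measure. Let $N$ be the number of pairs $a\in P$, $b\in Q$ with
$$|x_a-x_u|\leq L,\qquad|x_b-x_v|\leq L,\qquad|x_a-x_b|<\delta.$$
Then $\int N=c\,g(L)^2$. If $N>0$, then $w(P,Q)=0$ and $|x_u-x_v|\leq3L$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
g(L)^4\leq C\,J(|X|\leq3L)\int N^2.
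\end{equation}

Let $\nu$ be the distribution of $X$ under the restriction of $H$ to $\{|X|\leq2L,\ |Y|\leq L\}$. If two pairs $a,b$ and $a',b'$ are both counted by $N$, then $x_{a'}-x_a$ and $x_{b'}-x_b$ differ by at most $2$. Also, $a$ and $b$ confine the translation to a ball of radius $\delta$. Therefore
$$\int N^2\leq C\,(\nu\otimes\nu)(|X-X'|\leq2)\leq C\sum_{s\geq1}s^{1-d}\nu_s^2,\qquad\nu_s=\nu(s-1\leq|X|\leq s).$$
The second inequality holds because $\nu$ is rotation invariant.

We have two bounds on $\nu_s$. A shell of radius $s$ and width $1$ contains at most $Cs^{d-1}$ vertices, so $\nu_s\leq Cs^{d-1}g(L)\leq CKs^{d-1}L^2$. Next, $\nu_s=0$ for $s>3L$, and (\ref{eq:shell}) with $3L$ in place of $L$ gives $\nu_s\leq CK^{3/2}s^{17/5}L^2$. Let $S\geq1$. Use the first bound for $s\leq S$ and the second for $s>S$. Since $1-d+34/5\leq-6/5$,
$$\int N^2\leq CL^4\big(K^2S^d+K^3S^{-1/5}\big).$$
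Insert this and (\ref{eq:J}) in (\ref{eq:cs}), divide by $L^8$, and take the supremum over $L$. We obtain
$$K^4\leq C\big(K^3S^d+K^4S^{-1/5}\big),$$
where $C$ depends on neither $z$ nor $S$. Choose $S$ with $CS^{-1/5}\leq1/2$. Then $K\leq2CS^d$.
\end{proof}

Now let $L\to\infty$ in (\ref{eq:shell}) and (\ref{eq:len}), divide by $\chi$, and use rotation invariance. With $\varphi(x)=(1+|x|)^{22/5-d}$, we get the following bounds for a random arm $A$.

\begin{corollary}\label{density}
For all $x\in\R^d$ and $r\geq1$,
\begin{align}
\E_z\,\#\{v\in A:|x_v-x|\leq1\}&\leq C\varphi(x),\label{eq:dens}\\
\E_z\sum_{v\in A:\ |x_v|\leq r}(\mbox{number of edges from the root to }v)&\leq Cr^6.\label{eq:depth}
\end{align}
\end{corollary}

Note that $\varphi\in L^2(\R^d)$, since $d>44/5$.

\section{Infinite polymers}
\label{sec:inf}

In this section we show that the neighborhood of the root of an arm has a limit as $z\uparrow z_c$, and that it becomes independent of the large-scale shape. We begin with a surgery in the spirit of \cite{an, th}.

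\begin{lemma}\label{join}
Let $A_1,A_2,A_3$ be independent random polymers, finite or infinite, that are rooted at the origin and satisfy (\ref{eq:dens}). For every $\e>0$ there are $L,m,c>0$, depending only on $\e$, the model and the constant in (\ref{eq:dens}), such that the following holds with probability at least $1-\e$. There are vertices $b_i\in A_i$ with $|x_{b_i}|\leq L$, and a set of $\beta^{\otimes3m}$-measure at least $c$ of triples of paths with $m$ edges, with this property. If we attach the $i$th path to $b_i$ and translate the three pieces so that the free ends of the paths coincide, then every new factor $U$ equals $1$.
\end{lemma}

\begin{proof}
Take unit vectors $e_1,e_2,e_3$ at mutual angles $2\pi/3$. Let $t_i\geq2$ be the supremum of the $t$ for which $te_i$ is within distance $2$ of a vertex of $A_i$. Since $\varphi$ is integrable along rays, we can fix $L$ so that all $t_i\leq L-2$ with probability at least $1-\e/2$. Let $b_i$ be a vertex at distance exactly $2$ from $t_ie_i$, and let $h_i$ be the midpoint of these two points. Consider the path with unit steps
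$$x_{b_i},\ h_i,\ t_ie_i,\ (t_i+1)e_i,\ \ldots,\ (t_i+m-2)e_i.$$
Its vertices after $h_i$ are at distance at least $2$ from $A_i$. Let $x$ be a vertex of $A_i$ or of the path, other than $h_i$ and its two neighbors. Then
$$|x-h_i|^2=\tfrac12|x-x_{b_i}|^2+\tfrac12|x-t_ie_i|^2-1\geq1+\delta^2/2.$$

Move the free ends to the origin. The root of $A_i$ is then within $L$ of $-me_i$. Let $i\neq j$. By (\ref{eq:dens}), the probability that $A_i$ comes within distance $2$ of $A_j$ or of the $j$th path is at most
$$C_L\big((\varphi*\varphi)(me_i-me_j)+m\varphi(me_i)\big).$$
This tends to $0$ as $m\to\infty$, because $\varphi\in L^2$. For large $m$, vertices of different paths, other than the origin, are at least $\sqrt3$ apart. So we can fix $m$ such that, with probability at least $1-\e$, all new nonadjacent pairs are at distance at least $(1+\delta^2/2)^{1/2}$. They remain more than $1$ apart if the $3m$ steps are perturbed by a small fixed amount. These perturbations have measure at least $c$, since $\beta$ is rotation invariant and $1$ is in the support of $R$.
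\end{proof}

Apply the lemma to three arms, with $\e=1/2$. The common end of the paths is the median of the three tips. So the resulting polymer and its tips determine the paths and the arms, except for at most $CL^d$ choices of each root. This proves the first of the bounds
\begin{equation}\label{eq:chi}
z\chi'\geq c\chi^3,\qquad c\leq\chi^2\cdot(z_c-z)\leq C,\qquad\E_z\,e^{c|A|/\chi^2}\leq C.
\end{equation}
The second follows by integration and Lemma \ref{lower}. The third follows from the second for small $c$, since the expectation equals $\chi(ze^{c/\chi^2})/\chi(z)$.

Deleting the edges of the path from the root of an arm to its tip leaves rooted polymers $\omega_0,\omega_1,\ldots$, the {\bf ribs}. Let $y_0,y_1,\ldots$ be the vectors of the deleted edges, and call $(\omega_i,y_i)$ a {\bf step}. An {\bf infinite arm} is an infinite sequence of steps.

A bounded function of several arms, all rooted at the origin, is {\bf local} if for some $m$ and $r$ it depends only on the first $m$ steps of each arm and on the positions of those pairs of vertices that lie in different arms at distance at most $r$.

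Two arms are {\bf $M$-close} if they become translates of each other after we remove from each some initial ribs containing at most $M$ vertices in total. A uniformly bounded family of functions $\Psi_z$ on arms is {\bf slowly varying} if, for each $M$, we have $\Psi_z(A)-\Psi_z(A')\to0$ as $z\uparrow z_c$, uniformly over $M$-close arms $A,A'$.

\begin{proposition}\label{mix}
There is a probability measure $\lambda$ on infinite arms, satisfying (\ref{eq:dens}), such that for independent arms $A_1,\ldots,A_s$, local $F$ and slowly varying $\Psi^1_z,\ldots,\Psi^s_z$,
$$\E_z\Big[F(A_1,\ldots,A_s)\prod_i\Psi_z^i(A_i)\Big]=\lambda^{\otimes s}(F)\prod_i\E_z\Psi^i_z+o(1)\qquad\mbox{as }z\uparrow z_c.$$
\end{proposition}

\begin{proof}
By linearity we may assume that all the $\Psi$ take values in $[1,2]$. Consider the tilted laws $\Psi_z\PP_z/\E_z\Psi_z$.

{\it Subsequential limits.} By Theorem \ref{ir}, the measure $\mu_{z_c}$ on rooted polymers has finite mass $\rho(z_c)$. Dropping factors $U$ shows that the tilted law of the first $m$ steps is at most twice the $m$th power of the product of this measure with $\beta$. It also shows that the probability of having fewer than $m$ steps is $O(1/\chi)$. Use weak-$*$ compactness of bounded densities and a diagonal argument. Every sequence of tilted laws with $z\uparrow z_c$ then has a subsequence that converges, on all bounded measurable functions of finitely many steps, to a law on infinite arms. The same holds for products of such laws.

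Corollary \ref{density} holds for the tilted laws, and by monotone convergence for their limits. Take two independent arms, and fix $r$. The probability that some pair of their vertices within distance $r$ involves a vertex outside the first $m$ ribs is, for large $S$, at most
$$C_r\int_{|x|>S/2}\varphi^2\,dx+C(S+r)^6/m.$$
This is uniformly small if we choose first $S$ and then $m$ large. Hence expectations of local functions converge along the subsequence. It remains to show that any two limits $\lambda$ and $\lambda'$, along $(z_n,\Psi_n)$ and $(z_n',\Psi_n')$, are equal.

{\it Joining by an edge.} Let
$$\Pi_{\lambda,\lambda'}=w(A,B+y)\,\lambda(dA)\,\beta(dy)\,\lambda'(dB).$$
Join the roots by the edge $y$, and read $A$ backward and $B$ forward. This makes $\Pi_{\lambda,\lambda'}$ a finite measure on two-sided sequences of steps. We claim that it is shift invariant.

Before the limit, it is a measure on polymers with two tips and a marked edge between them. Its density with respect to $\mu_1$ times counting measure is proportional to $z_n^{|A|}(z_n')^{|B|}\Psi_n(A)\Psi_n'(B)$. Moving the marked edge past a rib with at most $M$ vertices multiplies the density by a factor that tends to $1$ uniformly. Since $w$ is local, we can let $n\to\infty$ and then $M\to\infty$, which proves the claim.

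{\it Joining by a path.} Given $A$ and $B$, choose vertices $a\in A$, $b\in B$ and join them by a path with $k\geq1$ edges, translating $B$ accordingly. Give these choices the measure $z_c^{k-1}\beta^{\otimes k}$ times the product of the new factors $U$, summed over $a,b,k$. This is a $\sigma$-finite kernel $\mathcal K(A,B;\cdot)$ that does not depend on $\lambda,\lambda'$. By Lemma \ref{join}, with the third arm discarded, it is nonzero for $\lambda\otimes\lambda'$-almost every pair. Let $\widetilde\Pi_{\lambda,\lambda'}=(\lambda\otimes\lambda')\mathcal K$ be the joint measure of the pair and the choices.

Cutting the last edge $y$ of the path gives two arms $A',B'$ rooted at its ends. The original data are equivalent to $(A',y,B')$ together with $k$ and the two old roots. We claim that under this bijection
\begin{equation}\label{eq:tilde}
\widetilde\Pi_{\lambda,\lambda'}=\Pi_{\lambda,\lambda'}\times(\mbox{counting measure on the possible $k$ and old roots}).
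\end{equation}
Restrict both sides to the set where the path, and the ribs of $A$ and $B$ up to those containing $a$ and $b$, have at most $M$ vertices in total. There the number of discrete choices is bounded, and a function of finitely many steps in one description is such a function in the other. Before the limit, the two sides differ only by the factor
$$(z_n/z_c)^{k-1}\,\frac{\Psi_n(A')\Psi_n'(B')}{\Psi_n(A)\Psi'_n(B)},$$
which tends to $1$ uniformly. All the weights are local. Letting $n\to\infty$ and then $M\to\infty$ proves (\ref{eq:tilde}). In particular $\Pi_{\lambda,\lambda'}\neq0$.

{\it Uniqueness.} Let $f$ be a bounded function of finitely many steps of a two-sided sequence. By Birkhoff's theorem, the averages of $f$ over forward shifts and over backward shifts converge $\Pi_{\lambda,\lambda'}$-almost everywhere to the same limit. The forward limit is a function $f^+(B)$, and the backward limit is a function $f^-(A)$. Neither changes when an initial segment of the arm is replaced by another.

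By (\ref{eq:tilde}), $f^-(A)=f^+(B)$ almost everywhere for $\widetilde\Pi_{\lambda,\lambda'}$, and hence for $\lambda\otimes\lambda'$. By independence both sides are almost surely constant. Thus $\Pi_{\lambda,\lambda'}(f)/\Pi_{\lambda,\lambda'}(1)$ is the $\lambda$-almost sure value of $f^-$, which does not depend on $\lambda'$. So $\Pi_{\lambda,\lambda'}$ is proportional to $\Pi_{\lambda,\lambda}$. By (\ref{eq:tilde}) again, $(\lambda\otimes\lambda')\mathcal K$ is proportional to $(\lambda\otimes\lambda)\mathcal K$. Since $\mathcal K$ is nonzero almost everywhere for both products, $\lambda'=\lambda$.
\end{proof}

\section{The proof of Theorem \ref{main}}
\label{sec:proof}

In this section we express $p$ and $\kappa$ through $\lambda$ and compute the limiting moments. For high-dimensional percolation, limits of $k$-point functions were recently obtained in \cite{cchs, bh}; passing from a decoupling at branch points to the moments is a known strategy in that setting.

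By the last bound in (\ref{eq:chi}), Proposition \ref{mix} remains valid when each $\Psi^i_z$ is a product of factors of the form
$$e^{ik\cdot X/\sqrt\chi}\qquad\mbox{and}\qquad\chi^{-2}\sum_{v\in A}e^{ik\cdot x_v/\sqrt\chi},\qquad k\in\R^d.$$
Indeed, such a product is slowly varying after multiplication by a Lipschitz cutoff in $|A|/\chi^2$, and the error caused by the cutoff is uniformly small.

\begin{proof}[Proof of {\rm (a)} and {\rm (b)}]
Glue three arms at a vertex $o$. With probability tending to $1$, no tip equals $o$. In that case the polymer with its three tips arises from exactly $3^{\deg o-3}$ distributions of the branches. The function
$$F_3=3^{3-\deg o}\prod_{i<j}w^\circ(A_i,A_j)$$
is local, so
$$z\chi'/\chi^3\to p:=z_c^{-2}\lambda^{\otimes3}(F_3).$$
By (\ref{eq:chi}), $p>0$. Thus $(\chi^{-2})'\to-2p/z_c$, which gives the asymptotics of $\chi$. Karamata's Tauberian theorem yields $\sum_{k\leq n}k^2V_kz_c^k/k!\sim\sqrt{2n/(\pi p)}$, and (b) follows by summation by parts.

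Let $N(P,Q)$ be the number of pairs $a\in P$, $b\in Q$ at distance less than $1$. It is positive whenever $w(P,Q)<1$. Distribute the weight $1-w$ equally among these pairs, and take the chosen pair as roots. This gives
\begin{equation}\label{eq:Jarm}
J(f)=\chi^2\int_{|y|<1}\E_z\Big[\frac{1-w(A,B+y)}{N(A,B+y)}\,f\big(X(B)+y-X(A)\big)\Big]dy.
\end{equation}
Define
$$\kappa=\lambda^{\otimes2}\Big(\int_{|y|<1}\frac{1-w(A,B+y)}{N(A,B+y)}\,dy\Big).$$
Here $w=0$ for $|y|<\delta$, and $N$ is almost surely finite because $\varphi\in L^2$. So $\kappa>0$. By (\ref{eq:w2}) and Proposition \ref{mix}, $\chi\xi^2=dJ(1)\sim d\kappa\chi^2$.
\end{proof}

\begin{proof}[Proof of {\rm (c)}]
Let $\gamma_z(k)=\E_ze^{ik\cdot X/\sqrt\chi}$. These functions are real and even, and they are uniformly Lipschitz by Lemma \ref{lower}. Apply (\ref{eq:w2}) to $\Phi=i\chi^{-1/2}k\,e^{ik\cdot X/\sqrt\chi}$. By (\ref{eq:Jarm}) and Proposition \ref{mix},
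$$k\cdot\nabla\gamma_z(k)=-|k|^2\big(\kappa\gamma_z(k)^2+o(1)\big),$$
where the error is uniformly bounded and tends to $0$ for each $k$. Hence any subsequential limit $\gamma$ satisfies $\frac d{dt}\gamma(tk)=-\kappa t|k|^2\gamma(tk)^2$ and $\gamma(0)=1$. It follows that
$$\gamma_z(k)\to\gamma(k)=(1+\kappa|k|^2/2)^{-1}.$$

For a finite nonempty set $S$ and vectors $k_j$, $j\in S$, let
$$\Gamma_S=\chi^{1-2|S|}\int\sum_{a}\ \sum_{(v_j)_{j\in S}}\ \prod_{j\in S}e^{ik_j\cdot(x_{v_j}-x_a)/\sqrt\chi}\,d\mu_z.$$
Thus $\Gamma_{\{j\}}=\gamma_z(k_j)$. Consider the subtree spanned by $a$ and the $v_j$, and cut it at its marked vertices and branch points. Cutting the polymer into arms at the same vertices shows that the configurations with $m$ segments have mass $O(\chi^m)$. We have $m\leq2|S|-1$, with equality only when the marks are distinct leaves of the subtree and its branch points are trivalent. All other configurations contribute $o(1)$ to $\Gamma_S$.

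For $|S|\geq2$, cut the polymer at the branch point $o$ of the subtree that is nearest to $a$. This gives one arm with tip $a$, and two arms carrying the marks of the blocks $S',S''$ of a partition of $S$. In each of the latter we take one mark as the tip. Conversely, gluing three such arms gives a configuration of the trivalent kind, apart from a negligible set, by the preceding estimate applied to each arm. Each configuration arises $3^{\deg o-3}$ times. So Proposition \ref{mix} with $F=F_3$ gives
$$\Gamma_S=p\,\gamma\Big(\sum_{j\in S}k_j\Big)\sum_{\{S',S''\}}\Gamma_{S'}\Gamma_{S''}+o(1).$$

Let $W_z=|A|/(p\chi^2)$, and let $\emp_z$ be the uniform probability measure on the points $x_v/\sqrt\chi$, $v\in A$. The tip is a uniform vertex of $A$, so the left hand side below equals $p^{1-s}\Gamma_{[s]}$. By induction,
\begin{equation}\label{eq:mom}
\E_z\Big[W_z^{s-1}\prod_{j=1}^s\widehat\emp_z(k_j)\Big]\to\sum_T\prod_{e\in T}\gamma(k_e).
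\end{equation}
Here $T$ runs over the trivalent trees with leaves $0,1,\ldots,s$, and $k_e$ is the sum of the $k_j$ over the leaves that $e$ separates from $0$.

The moments of $\ise$ are given by \cite{al, ds}
\begin{equation}\label{eq:ise}
\E\prod_{j=1}^s\widehat\ise(k_j)=\sum_T\int_{\R_+^{2s-1}}te^{-t^2/2}\prod_{e\in T}e^{-|k_e|^2t_e/2}\,dt_e,\qquad t=\sum_et_e.
\end{equation}
Let $W$ be independent of $\ise$ with density $(2\pi x)^{-1/2}e^{-x/2}$ on $(0,\infty)$. Let $\emp$ be $\ise$ dilated by $\kappa^{1/2}W^{1/4}$. Substitute $\tau_e=W^{1/2}t_e$ in (\ref{eq:ise}), and use
$$\int_0^\infty\frac{\tau}{\sqrt{2\pi x^3}}\,e^{-\tau^2/(2x)-x/2}\,dx=e^{-\tau}.$$
This shows that $\E[W^{s-1}\prod_j\widehat\emp(k_j)]$ equals the right hand side of (\ref{eq:mom}).

Taking one $k_j$ equal to $0$, we see that all joint moments of the variables $W_z\widehat\emp_z(k)$ converge to those of the variables $W\widehat\emp(k)$. These families are closed under complex conjugation. The limiting variables are bounded by $W$, which has an exponential moment, so the moments determine their law. The pairs $(W_z,\emp_z)$ are tight, by (\ref{eq:chi}) and $\xi^2\leq C\chi$. Since $W>0$ almost surely, they converge in law to $(W,\emp)$. Finally $|A|^{1/4}=(pW_z)^{1/4}\sqrt\chi$, which gives (c).
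\end{proof}

\section{Polymers below eight dimensions}
\label{sec:low}

In this section we prove Theorem \ref{low}. It is a hyperscaling inequality, of the kind considered for lattice polymers by Tasaki and Hara \cite{th}.

\begin{proof}[Proof of Theorem \ref{low}]
Write $r_n=nV_nz_c^n/n!$, and suppose that $\sum_nn^tr_n<\infty$. For rooted polymers of orders $k$ and $l$, the translations with $w<1$ and with roots within distance $2L$ have measure at most $C\min(kl,L^d)$. For $L\geq1$ we have $\min(kl,L^d)\leq(kl)^tL^4$. By dominated convergence, at $z=z_c$,
$$J(|X|\leq2L)\leq C\sum_{k,l}r_kr_l\min(kl,L^d)=o(L^4).$$

Apply (\ref{eq:w2}) to $\Phi=\theta(|X|/L)X$, where $\theta$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Letting $z\uparrow z_c$, we get
$$\tfrac14L^2\,G(L/2<|X|\leq L)\leq d\,J(|X|\leq2L)=o(L^4).$$
Also $g(1)\leq C\sum_nr_n<\infty$. Summing over dyadic $L$ gives $g(L)=o(L^2)$, which contradicts Lemma \ref{lower}.

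For the last assertion, suppose that $\rho(z_c)-\rho(z)=O((z_c-z)^\alpha)$. Taking $z=z_ce^{-1/n}$ gives $\sum_{k\geq n}r_k=O(n^{-\alpha})$. By what we have proved, this tail bound is impossible for $\alpha>t$. Each of (a) and (b) would give it with $\alpha=1/2$, while $t\leq3/7$ for $d\leq7$.
\end{proof}

\section{Volumes of polymers and the hard-sphere gas}
\label{sec:gas}

In this section we transfer our results to the gas in $\R^D$, $D=d-2$, with pair Boltzmann factor $U$. After scaling, this covers every nonincreasing radial pair potential with a hard core and finite range. Its pressure at activity $\zeta$ is the Mayer series $\sum_nb_n\zeta^n$, where
$$n!\,b_n=\int_{(\R^D)^{n-1}}\sum_{\Gamma}\prod_{ij\in\Gamma}\big(U(x_i-x_j)-1\big)\,dx_2\cdots dx_n$$
and $\Gamma$ runs over the connected graphs on $[n]$. Its density is $\rho_{\rm gas}(\zeta)=\sum_nnb_n\zeta^n$.

The formula of Brydges and Imbrie \cite{bi} is
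\begin{equation}\label{eq:bi}
V_n=(-2\pi)^{n-1}n!\,b_n,\qquad\mbox{that is,}\qquad\rho_{\rm gas}(\zeta)=-2\pi\rho(-\zeta/2\pi).
\end{equation}
For a general law of $R$ it follows from the projection argument of \cite{kw}, as we now recall. Fix the $R_{ij}$ and the projections $x_i$ of the vertices to $\R^D$. The measure $R^{-1}\sigma_R$ is Lebesgue measure on a ball of $\R^D$ times the angle in the remaining plane. In that plane the vertices form a connected branched polymer for the arrangement of the graph $\{ij:|x_i-x_j|<R_{ij}\}$. By \cite[Theorem 1]{mp} and Whitney's formula, these planar polymers have volume $(-2\pi)^{n-1}\sum(-1)^{|E(\Gamma)|}$, summed over the connected spanning subgraphs $\Gamma$ of that graph. Averaging over the $R_{ij}$ and integrating over the $x_i$ gives (\ref{eq:bi}).

Thus the Mayer series has a singularity on its circle of convergence at $\zeta_c=-2\pi z_c$, the {\bf repulsive-core singularity}. Poland \cite{po} proposed that its exponent depends only on $D$. Lai and Fisher \cite{lf} proposed that it is the Yang--Lee edge exponent, which is predicted to equal $1/2$ for $D>6$. Integrating Theorem \ref{main}(a), and using the last paragraph of the proof of Theorem \ref{low}, we obtain the following.

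\begin{corollary}\label{gas}
Consider the hard-sphere gas in $\R^D$, or any of the gases above. If $D\geq7$, then $\rho_{\rm gas}(\zeta_c)$ is finite and
$$\rho_{\rm gas}(\zeta)-\rho_{\rm gas}(\zeta_c)\sim2\pi\sqrt{2/p}\ (1-\zeta/\zeta_c)^{1/2}\qquad\mbox{as }\zeta\downarrow\zeta_c.$$
If $3\leq D\leq5$, then $\rho_{\rm gas}$ satisfies no H\"older condition at $\zeta_c$ with exponent greater than $(D-2)/(D+2)$. If $D\leq2$, then $\rho_{\rm gas}$ diverges at $\zeta_c$.
\end{corollary}

Theorem \ref{main} describes $V_n$ only through sums over $n$. We expect that the averaging can be removed, as it can for spread-out lattice trees \cite{hs2, ds}.

\begin{conjecture}
For $d\geq9$ we have $V_n/n!\sim(2\pi p)^{-1/2}z_c^{-n}n^{-5/2}$, and Theorem \ref{main}{\rm (c)} holds for polymers of order exactly $n$.
\end{conjecture}

\end{document}
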